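\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\T}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\zb}{{\bar z}}
\newcommand{\tb}{{\bar t}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\WP}{\mathrm{WP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\head}[1]{\medskip\noindent\textit{#1.}\ }
\title{Moduli space is K\"ahler hyperbolic with the least possible distortion}
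\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Throughout this paper $\M_{g,n}$ is the moduli space of $n$-times punctured Riemann surfaces of genus $g$, $\T_{g,n}$ is its Teichm\"uller space, and $r=3g-3+n\ge1$ is their complex dimension.

McMullen proved that the Teichm\"uller metric $\|v\|_T$ agrees, up to a bounded factor, with a K\"ahler hyperbolic metric \cite{Mc}. The factor has to grow with $r$. Near a maximally degenerate surface the Teichm\"uller unit ball is almost a polydisk, and no ellipsoid approximates a polydisk to within a factor smaller than $\sqrt r$.

We will see that this is the only obstruction. A canonical K\"ahler hyperbolic metric attains the factor $\sqrt r$ for every $(g,n)$.

\head{Definitions}
A form is $d$(\emph{bounded}) if it has a bounded primitive. Following \cite{Gr} and \cite{Mc}, we call a K\"ahler metric on $\M_{g,n}$ \emph{K\"ahler hyperbolic} when:
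\begin{enumerate}
\item its K\"ahler form is $d$(bounded) on $\T_{g,n}$;
\item it is complete, with finite total volume;
\item its sectional curvatures are bounded in absolute value; and
\item its injectivity radius on $\T_{g,n}$ has a positive lower bound.
\end{enumerate}

Our main result is:

\begin{theorem}[Optimal distortion]\label{thm:main}
There is a real-analytic K\"ahler hyperbolic metric $h$ on $\M_{g,n}$ such that every tangent vector satisfies
\begin{equation}\label{eq:main}
\|v\|_T^2\;\le\;h(v,v)\;\le\;(3g-3+n)\,\|v\|_T^2 .
\end{equation}
\end{theorem}

The constant cannot be lowered, even if one gives up the K\"ahler condition and invariance under the mapping class group.

\begin{theorem}[Sharpness]\label{thm:sharp}
If a Riemannian metric $h'$ on $\T_{g,n}$ satisfies $\|v\|_T^2\le h'(v,v)\le K\|v\|_T^2$ for all $v$, then $K\ge 3g-3+n$.
\end{theorem}

\head{The balanced metric}
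The cotangent space to $\T_{g,n}$ at $X$ is the space $Q(X)$ of integrable holomorphic quadratic differentials. For a basis $\Phi=(\phi_1,\dots,\phi_r)$ of $Q(X)$, put $|\Phi|=(\sum|\phi_i|^2)^{1/2}$ and
\begin{equation}\label{eq:u}
u(\Phi)=\max_{G\in \mathrm{GL}_r(\C)}\Big(\log|\det G|-\int_X|G\Phi|\Big).
\end{equation}
Then $\|\phi_1\wedge\dots\wedge\phi_r\|=e^{-u(\Phi)}$ is a norm on the line bundle $\lambda_2=\det Q$. Letting $\Phi$ vary holomorphically with $X$, we define $h$ by its K\"ahler form
\[
\omega=\tfrac i2\,\ddb u .
\]
No parameters or cutoff functions enter the definition.

Since $\omega$ is a curvature form, Teichm\"uller area is controlled on both sides by an integer.

\begin{corollary}[Area and degree]
For a holomorphic family of surfaces of type $(g,n)$ over a compact Riemann surface $Y$, the Teichm\"uller area of $Y$ satisfies
\[
\area_T(Y)\le\tfrac\pi2\deg(\lambda_2|Y)\le(3g-3+n)\area_T(Y).
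\]
\end{corollary}

\begin{proof}
The Chern form of $\lambda_2$ is $(2/\pi)\omega$. Integrate \eqref{eq:main} over $Y$.
\end{proof}

\head{Outline of the proof}
The maximum in \eqref{eq:u} singles out a \emph{balanced} basis of $Q(X)$ (\S\ref{sec:frames}). Using this basis we compute $h(v,v)$ and write it as an integral of four squares (\S\ref{sec:squares}). The upper bound in \eqref{eq:main} is then immediate. The lower bound is asymptotically an equality at every cusp, so no constant can be wasted; we obtain it by one further integration by parts, with a suitable weight (\S\ref{sec:compare}).

The remaining estimates take place near a stable curve. We determine the size of $|\Phi|$ there (\S\ref{sec:stable}), and deduce that all derivatives of $u$ are bounded in polydisks of definite Teichm\"uller size (\S\ref{sec:geometry}). Finally, Mumford's relations express $\omega$ through the Weil--Petersson and Siegel forms and a Lipschitz function, which shows that $\omega$ is $d$(bounded) (\S\ref{sec:dbounded}).

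\head{Negative curvature}
McMullen's theorem can also be strengthened in the direction of curvature. Liu, Sun and Yau constructed a K\"ahler metric, comparable to the Teichm\"uller metric, with negatively pinched holomorphic sectional and Ricci curvatures \cite{LSY}. In the Appendix we obtain a sign for every bisectional curvature.

\begin{theorem}[Bisectional curvature]\label{thm:bisec}
The Teichm\"uller metric on $\M_{g,n}$ is comparable to a K\"ahler hyperbolic metric of negative holomorphic bisectional curvature, whose holomorphic sectional and Ricci curvatures are bounded above by a negative constant.
\end{theorem}

This is a second metric, and we do not know if $h$ itself has these properties. Nor do we estimate how the bounds in conditions (1), (3) and (4) depend on $(g,n)$.

\head{References}
The K\"ahler--Einstein, Ricci and Bergman metrics are also comparable to the Teichm\"uller metric \cite{LSY}, \cite{Ch}, \cite{Ye}. As far as we know, the best constant for a K\"ahler metric had not been determined. John's theorem \cite{Jo} provides an inner product satisfying \eqref{eq:main} on each tangent space, but gives no reason for the resulting metric to be K\"ahler.

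Balanced bases are not new. They are the bases found by Lewis for subspaces of $L^1$ \cite{Le}, and they correspond to the canonically balanced metrics of Donaldson \cite{Do}. Berman proved that such metrics are positively curved in families \cite{Bm}, using a theorem of Berndtsson \cite{Bn}. What we add is the sharp two-sided bound and the uniform control at infinity. Our frames near a stable curve are like those of Masur \cite{Mas}, and the use of Cauchy estimates to bound curvature follows \cite[\S8]{Mc}. The covers in the Appendix are in the spirit of Looijenga's Prym level structures \cite{Lo}.

\head{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constant $C$ may depend on $(g,n)$ and on a chart for $\Mbar_{g,n}$; only finitely many charts are needed. The Hermitian product on $\C^r$ is $\ip{a,b}=\sum a_i\bar b_i$. The subscripts $z,\zb,t,\tb$ denote derivatives.

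\section{Balanced frames}\label{sec:frames}

This section fixes conventions and shows that $\omega$ is a well-defined real-analytic form.

\head{The Teichm\"uller norm}
For $\phi\in Q(X)$ we have $\|\phi\|_T=\int_X|\phi|$. A tangent vector $v$ is represented by a Beltrami differential $\mu$, with $\phi(v)=\int_X\phi\mu$, and $\|v\|_T$ is the dual norm. Integrals are computed with Lebesgue measure in local coordinates.

For $r=1$ the Teichm\"uller metric is the metric of curvature $-4$ on $\HH$. It coincides with $h$, and the results of the Introduction are immediate. From now on we assume $r\ge2$.

\head{Punctures}
Regard each puncture as an orbifold point of order two. Then $X=\HH/\Gamma$ with $\Gamma$ cocompact, and the Teichm\"uller space of $\Gamma$ is $\T_{g,n}$ \cite{BG}. Since $dy^2/y=4\,dz^2$ for $y=z^2$, the space $Q(X)$ consists of the $\Gamma$-invariant holomorphic quadratic differentials on $\HH$.

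In \S\S\ref{sec:frames}--\ref{sec:compare}, a smooth tensor on $X$ means a smooth $\Gamma$-invariant tensor on $\HH$. Stokes' theorem and Serre duality hold for these tensors: pass to a torsion-free normal subgroup of finite index, and average.

\begin{lemma}\label{lem:bpf}
Let $C$ be a closed Riemann surface and $E\subset C$ a finite set, with $C-E$ hyperbolic. Then $2K_C+E$ has no base point, unless $C-E$ is a thrice-punctured sphere or a once-punctured torus.
\end{lemma}

\begin{proof}
In all other cases its degree is at least twice the genus of $C$.
\end{proof}

A \emph{frame} is a basis $\Phi$ of $Q(X)$, viewed as a $\C^r$-valued quadratic differential. By the lemma $\Phi$ has no zeros, so $|\Phi|$ is a smooth positive area form. The frame is \emph{balanced} if
\[
\int_X\frac{\phi_i\bar\phi_j}{|\Phi|}=\delta_{ij}.
\]

\begin{proposition}\label{prop:balanced}
The maximum in \eqref{eq:u} is attained exactly when $G\Phi$ is balanced. Such a $G$ exists, and is unique up to a unitary factor on the left. If $\Phi$ is balanced, the Hessian at $B=0$ of the function
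$B\mapsto\tr B-\int|e^B\Phi|$ on Hermitian matrices is at most $-\tr B^2$.
\end{proposition}

\begin{proof}
The integral $\int|G\Phi|$ is a norm on matrices. So the function in \eqref{eq:u} tends to $-\infty$ as $G\to\infty$ or $\det G\to0$, and it has a maximum. It is unchanged by unitary factors on the left. For $B$ Hermitian, $x$ real and $\Psi=e^{xB}\Phi$, we have
\[
\frac{d|\Psi|}{dx}=\frac{\ip{B\Psi,\Psi}}{|\Psi|},\qquad
\frac{d^2|\Psi|}{dx^2}=\frac{2|B\Psi|^2}{|\Psi|}-\frac{\ip{B\Psi,\Psi}^2}{|\Psi|^3}\ge\frac{|B\Psi|^2}{|\Psi|}.
\]
The first formula shows that the critical points are the balanced frames. The second gives the bound on the Hessian, and shows that $x\tr B-\int|e^{xB}\Phi|$ is strictly concave for $B\neq0$. By polar decomposition, a critical point is therefore the only maximum up to unitary factors.
\end{proof}

When $\Phi$ is balanced we write $\nu=|\Phi|$. Every $\psi\in Q(X)$ has the form $\ip{\Phi,a}$ with $a\in\C^r$, and
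\[
\int\nu=r,\qquad\int\frac{|\psi|^2}{\nu}=|a|^2,\qquad|\psi|\le|a|\,\nu .
\]
These relations and the Cauchy--Schwarz inequality give Lewis's bounds
\begin{equation}\label{eq:lewis}
|a|\le\|\psi\|_T\le\sqrt r\,|a| .
\end{equation}

\head{Varying the surface}
Let $\mu$ be a smooth Beltrami differential representing $v$. Extend it by zero outside $\HH$, and let $f_t$ be the normalized solution of $f_\zb=t\mu f_z$. It is holomorphic in $t$ \cite{AB} and smooth on $\HH$, and it determines a holomorphic curve $X_t$ tangent to $v$.

Given a holomorphic frame $\Phi_t$ along $X_t$, set $\Psi_t=(\Phi_t\circ f_t)\,(f_t)_z^2$. This is a smooth $\C^r$-valued quadratic differential on $X$, depending holomorphically on $t$. The chain rule and a change of variables give
\begin{equation}\label{eq:pull}
(\Psi_t)_\zb=t\,\big(\mu(\Psi_t)_z+2\mu_z\Psi_t\big),\qquad
\int_{X_t}|G\Phi_t|=\int_X|G\Psi_t|\,(1-|t\mu|^2).
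\end{equation}

The same formula holds with $\sum t_i\mu_i$ in place of $t\mu$. As $\Psi_t$ has no zeros, the integral is real-analytic in $(t,G)$. By Proposition \ref{prop:balanced} and the implicit function theorem, the positive definite maximizer and the value $u(\Phi_t)$ are real-analytic in $t$.

Finally $u(G\Phi)=u(\Phi)-\log|\det G|$, so a holomorphic change of frame alters $u$ by a pluriharmonic function. Hence $\omega$ is globally defined, closed, and invariant under the mapping class group. The associated Hermitian form is
\[
h(v,v)=\partial_t\partial_\tb\,u(\Phi_t)\big|_{t=0}.
\]

\section{The metric is a sum of squares}\label{sec:squares}

We now compute $h$ at a fixed surface $X$, with balanced frame $\Phi$ and $\nu=|\Phi|$.

At each point, let $P$ be the orthogonal projection of $\C^r$ onto $\Phi^\perp$, and write $W^\parallel=W-PW$. The cubic differential $\sigma=P\Phi_z$ satisfies
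\begin{equation}\label{eq:sigma}
\Phi_z=\sigma+2\frac{\nu_z}{\nu}\Phi,\qquad(\log\nu)_{z\zb}=\frac{|\sigma|^2}{2\nu^2}.
\end{equation}

Let $\eta$ be a smooth $\C^r$-valued vector field of type $\partial/\partial\zb$ with $\ip{\eta,\Phi}=0$. We associate to it a Beltrami differential $b$ and two functions:
\[
b=\frac{\ip{\eta,\sigma}}{\nu},\qquad k=\frac{|\eta|\,|\sigma|}{\nu},\qquad\nabla\eta=\frac{P(\nu\eta)_\zb}{\nu}.
\]
Differentiating the equation $\ip{\nu\eta,\Phi}=0$ gives $\ip{(\nu\eta)_\zb,\Phi}=-\nu^2b$. Thus
\begin{equation}\label{eq:split}
(\nu\eta)_\zb=\nu\,\nabla\eta-b\,\Phi .
\end{equation}

\begin{theorem}[Four squares]\label{thm:squares}
We have $h(v,v)\le\int|\mu|^2\nu$ for every smooth $\mu$ representing $v$. For a suitable smooth representative $\mu$ and a suitable $\eta$ as above,
\begin{equation}\label{eq:squares}
h(v,v)=\int_X\Big(\big|\mu+\tfrac12b\big|^2+\tfrac14|b|^2+\tfrac12|\nabla\eta|^2+\tfrac14k^2\Big)\,\nu .
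\end{equation}
\end{theorem}

The starting point is a variational formula.

\begin{lemma}\label{lem:var}
For every smooth $\mu$ representing $v$,
\[
h(v,v)=\int|\mu|^2\nu-\min_W q(W),\qquad q(W)=\int\frac{\frac14|W^\parallel|^2+\frac12|PW|^2}{\nu}.
\]
The minimum is taken over the smooth $\C^r$-valued quadratic differentials satisfying
\begin{equation}\label{eq:W}
W_\zb=\mu\Phi_z+2\mu_z\Phi .
\end{equation}
\end{lemma}

\begin{proof}
Extend $\Phi$ to a holomorphic frame $\Phi_t$, and write $\Psi_t=\Phi+tW+O(t^2)$. By \eqref{eq:pull}, $W$ satisfies \eqref{eq:W}. Two solutions of \eqref{eq:W} differ by $M\Phi$ for a constant matrix $M$. Replacing $\Phi_t$ by $e^{tM}\Phi_t$ adds $M\Phi$ to $W$, so every solution arises from some extension.

Let $A(t)=\int_{X_t}|\Phi_t|$. At $t=0$ we have
\[
\partial_t\partial_\tb|\Psi_t|=\frac{|W|^2}{2\nu}-\frac{|\ip{W,\Phi}|^2}{4\nu^3},
\]
which is the integrand of $q(W)$. So \eqref{eq:pull} gives $A_{t\tb}(0)=q(W)-\int|\mu|^2\nu$. The function $u(\Phi_t)+A(t)$ is nonnegative and vanishes at $t=0$. Hence $h(v,v)\ge\int|\mu|^2\nu-q(W)$ for every solution $W$.

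To get equality, write the maximizer for $\Phi_t$ as $e^{B(t)}$, where $B(t)=tM+\tb M^*+O(|t|^2)$ is Hermitian. The frame $e^{2tM}\Phi_t$ then has the maximizer
\[
e^{tM-\tb M^*}\,e^{B(t)}\,e^{-2tM}=I+O(|t|^2),
\]
because the first factor is unitary. A maximizer is a critical point, so for this frame $u+A=O(|t|^4)$. Equality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squares}]
The first assertion holds because $q\ge0$.

For the second, start with any smooth representative $\mu$. A solution $W$ of \eqref{eq:W} minimizes $q$ if and only if
\[
\int\frac{\ip{Y,\frac12W^\parallel+PW}}{\nu}=0\quad\text{for all }Y\in Q(X)^r .
\]
This says that the components of $\overline{(\frac12W^\parallel+PW)}/\nu$ are Beltrami differentials annihilating $Q(X)$. By Serre duality it is equivalent to the equation
\begin{equation}\label{eq:eta}
\tfrac12W^\parallel+PW=\nu\,\eta_z
\end{equation}
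for some smooth $\C^r$-valued field $\eta$ of type $\partial/\partial\zb$.

For any smooth vector field $\xi\,\partial/\partial z$, the substitution
\[
(\mu,\;W,\;\eta)\longmapsto(\mu+\xi_\zb,\;\;W+\xi\Phi_z+2\xi_z\Phi,\;\;\eta+\xi\Phi/\nu)
\]
preserves $v$ and equation \eqref{eq:W}. It also preserves \eqref{eq:eta}, since by \eqref{eq:sigma} both sides increase by $\xi\sigma+(\xi_z+\xi\nu_z/\nu)\Phi$. Taking $\xi=-\ip{\eta,\Phi}/\nu$, we arrange that $\ip{\eta,\Phi}=0$.

Since $\Phi$ is holomorphic, we then have $\ip{\eta_z,\Phi}=0$ too. Therefore $W^\parallel=0$, $W=\nu\eta_z$ and $q(W)=E/2$, where $E=\int|\eta_z|^2\nu$. Integration by parts and \eqref{eq:W} give
\[
E=-\int\ip{W_\zb,\eta}=-\int\mu\,\bar b\,\nu .
\]
Consequently
\begin{equation}\label{eq:hE}
\begin{split}
h(v,v)&=\int|\mu|^2\nu+\re\int\mu\bar b\,\nu+\frac E2\\
&=\int\Big(\big|\mu+\tfrac12b\big|^2-\tfrac14|b|^2\Big)\nu+\frac E2 .
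\end{split}
\end{equation}

It remains to evaluate $E$ by the Bochner formula. Pair the identity
\[
\nu^{-1}(\nu\eta_z)_\zb=\big(\nu^{-1}(\nu\eta)_\zb\big)_z-(\log\nu)_{z\zb}\,\eta
\]
with $\nu\eta$ and integrate by parts. Using \eqref{eq:sigma} and \eqref{eq:split}, we find
\[
E=\int\frac{|(\nu\eta)_\zb|^2}{\nu}+\int(\log\nu)_{z\zb}|\eta|^2\nu
=\int\Big(|\nabla\eta|^2+|b|^2+\tfrac12k^2\Big)\nu .
\]
Substitution in \eqref{eq:hE} yields \eqref{eq:squares}.
\end{proof}

\section{Comparison with the Teichm\"uller metric}\label{sec:compare}

The two inequalities in \eqref{eq:main} are established next. The first shows in particular that $h$ is positive definite, and so is a K\"ahler metric.

\begin{theorem}[Comparison]\label{thm:compare}
For all $v$ we have $\|v\|_T^2\le h(v,v)\le r\|v\|_T^2$.
\end{theorem}

\begin{proof}
We begin with the upper bound. The map $\psi\mapsto[\bar\psi/\nu]$ from $Q(X)$ to the tangent space is injective, hence bijective. So $v$ is represented by $\mu=\bar\psi/\nu$ for some $\psi=\ip{\Phi,a}$. By \eqref{eq:lewis},
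\[
|a|^2=\psi(v)\le\sqrt r\,|a|\,\|v\|_T .
\]
Thus $h(v,v)\le\int|\mu|^2\nu=|a|^2\le r\|v\|_T^2$.

For the lower bound, let $\psi=\ip{\Phi,a}$ with $|a|=1$. We must show that $|\psi(v)|^2\le h(v,v)\|\psi\|_T^2$. Consider the smooth function $s=|\psi|^2/\nu^2$, with values in $[0,1]$. It satisfies
\[
\int s\,\nu=1,\qquad\int\sqrt s\,\nu=\|\psi\|_T,\qquad|Pa|^2=1-s .
\]
From \eqref{eq:sigma} we get $s_z=\bar\psi\ip{\sigma,a}/\nu^2$.

Take $\mu$ and $\eta$ as in \eqref{eq:squares}. The vectors $\sigma$, $\eta$ and $\nabla\eta$ lie in $\Phi^\perp$, so $a$ may be replaced by $Pa$ when it is paired with any of them. This gives
\begin{equation}\label{eq:ptwise}
|\ip{\nabla\eta,a}|\le\sqrt{1-s}\,|\nabla\eta|,\qquad
|s_\zb\ip{\eta,a}|\le\sqrt s\,(1-s)\,k .
\end{equation}

Now apply Stokes' theorem to the $1$-form $s\ip{\nu\eta,a}\,dz$. By \eqref{eq:split}, the result is
\[
\int s\,b\,\psi=\int\big(s\ip{\nabla\eta,a}+s_\zb\ip{\eta,a}\big)\nu .
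\]
Therefore
\[
\psi(v)=\int\big(\mu+\tfrac12b\big)\psi-\frac12\int(1-s)\,b\,\psi-\frac12\int\big(s\ip{\nabla\eta,a}+s_\zb\ip{\eta,a}\big)\nu ,
\]
and by \eqref{eq:ptwise},
\[
|\psi(v)|\le\int\Big(\sqrt s\,\big|\mu+\tfrac12b\big|+\sqrt s(1-s)\frac{|b|}2+\frac{s\sqrt{1-s}}{\sqrt2}\,\frac{|\nabla\eta|}{\sqrt2}+\sqrt s(1-s)\frac k2\Big)\nu .
\]
The four terms match the four squares in \eqref{eq:squares}. By Cauchy--Schwarz,
\[
|\psi(v)|^2\le h(v,v)\int\Big(s+s(1-s)\big(2-\tfrac32s\big)\Big)\nu .
\]
On $[0,1]$ we have $\sqrt s\,(2-\frac32s)\le\frac89$, and so
\[
s(1-s)\big(2-\tfrac32s\big)\le\sqrt s\,(1-s)\le2(\sqrt s-s).
\]
Hence the last integral is at most $\int(2\sqrt s-s)\nu=2\|\psi\|_T-1\le\|\psi\|_T^2$, as required.
\end{proof}

The Teichm\"uller metric is complete, and gives $\M_{g,n}$ finite volume \cite[\S8]{Mc}. We conclude:

\begin{corollary}\label{cor:complete}
The metric $h$ is complete, and $(\M_{g,n},h)$ has finite volume.
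\end{corollary}

\section{Quadratic differentials near a stable curve}\label{sec:stable}

Here we describe $Q(X)$ near a point of the Deligne--Mumford compactification $\Mbar_{g,n}$. The description proves Theorem \ref{thm:sharp}, and gives a pointwise estimate needed in the next section.

\head{Charts}
We use the following facts from \cite[Ch.~XI, XIII]{ACG}. Let $Z$ be a stable $n$-pointed curve with $m\ge0$ nodes. It has a universal deformation $\pi:\cX\to U$ over a small polydisk with coordinates $t_1,\dots,t_r$. The space $\cX$ is smooth, and is given by $zw=t_j$ near the $j$th node. The fibers are smooth over $U^*=\{t_1\cdots t_m\ne0\}$.

Let $D$ be the divisor of marked points and $\cL=\omega_{\cX/U}^2(D)$. The bundle $\pi_*\cL$ has fiber $H^0(X_t,\cL)$ at each $t$. It is the logarithmic cotangent bundle of $U$, so it has the frame
\begin{equation}\label{eq:logframe}
dt_1/t_1,\dots,dt_m/t_m,\;dt_{m+1},\dots,dt_r .
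\end{equation}

A local generator of $\cL$ is $dz^2$ at an ordinary point, $dz^2/z$ at a marked point, and $dz^2/z^2$ at a node. Near the $j$th node, a section of $\cL$ has a unique expansion
\[
\big(R_j(t)+z\,\alpha(z,t)+w\,\beta(w,t)\big)\,dz^2/z^2
\]
with holomorphic coefficients.

For a component $C$ of the normalization of $Z$, let $Q(C)$ be the space of integrable holomorphic quadratic differentials on $C$ punctured at its marked points and nodes. At $t=0$ the kernel of $(R_1,\dots,R_m)$ is $\bigoplus Q(C)$, which has dimension $r-m$. So after shrinking $U$ we can choose a frame $\phi_1,\dots,\phi_r$ of $\pi_*\cL$ with $R_j(\phi_l)=\delta_{jl}$ identically. On $U^*$ put
\[
\eps_l=\frac1{\log(1/|t_l|)}\quad(l\le m),\qquad\eps_l=1\quad(l>m).
\]
We will shrink $U$ further when convenient.

\begin{lemma}\label{lem:norm}
On $U^*$ we have $\|\sum c_l\eps_l\phi_l\|_T\asymp|c|$ for $c\in\C^r$. The same holds for the frame \eqref{eq:logframe} in place of $(\phi_l)$.
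\end{lemma}

\begin{proof}
In the $j$th collar, $\phi_l=(\delta_{jl}+O(|z|+|w|))\,dz^2/z^2$. So for $j\le m$ the differential $\phi_j$ has mass $2\pi/\eps_j+O(1)$ in the $j$th collar and $O(1)$ elsewhere, while $\|\phi_l\|_T=O(1)$ for $l>m$. This gives the upper bound.

Let $\psi=\sum c_l\eps_l\phi_l$. Averaging over the circles $|z|=\text{const}$ shows that $\psi$ has mass $\gtrsim|c_j|$ in the $j$th collar. By linear independence of the $\phi_l$ on $Z$, its mass away from the nodes is $\gtrsim\max|c_l|\eps_l$. This gives the lower bound.

Now multiply the $l$th element of \eqref{eq:logframe} by $\eps_l$. The resulting frame is roughly orthonormal for the Kobayashi metric of a slightly larger punctured polydisk. That metric dominates the Teichm\"uller metric, by the Schwarz lemma. So the matrix expressing $(\eps_l\phi_l)$ in this frame is bounded. Its determinant does not involve the $\eps_l$ and is a nowhere vanishing holomorphic function on $U$. Hence the inverse matrix is bounded as well.
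\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp} (Sharpness)]
Choose $Z$ with $m=r$ nodes, and let $\psi_j=\phi_j/\|\phi_j\|_T$. As $t\to0$ these differentials concentrate in disjoint collars. So $\|\sum\pm\psi_j\|_T\to r$ for every choice of signs.

The norm dual to $h'$ satisfies $K^{-1}\|\psi\|_T^2\le\|\psi\|_{h'}^2\le\|\psi\|_T^2$. By the parallelogram law, some choice of signs gives $\|\sum\pm\psi_j\|_{h'}^2\le\sum\|\psi_j\|_{h'}^2\le r$. In the limit, $r^2/K\le r$.
\end{proof}

\head{The size of the frame}
Let $f_l$ be the coefficient of $\phi_l$ with respect to a local generator of $\cL$, and set
\[
\rho=\Big(\sum\eps_l^2|f_l|^2\Big)^{1/2}.
\]
Let $I_C$ be the set of nodes lying on $C$. We call $C$ a \emph{pair of pants} if $Q(C)=0$, and put
\[
a_C=\max_{j\in I_C}\eps_j\ \text{ if $C$ is a pair of pants},\qquad a_C=1\ \text{ otherwise}.
\]
A branch of a node is a \emph{tail} if the node cuts off, on that side, an unmarked curve of arithmetic genus one.

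\begin{theorem}[Density]\label{thm:density}
Let $x$ be a point of $C$. The following estimates hold over $U^*$, in a neighborhood of the image of $x$ in $\cX$.
\begin{enumerate}
\item If $x$ does not lie over a node, then $\rho\asymp a_C$.
\item If $x$ is the point $z=0$ on the branch $w=0$ of the $j$th node, then
\[
\rho\asymp\eps_j+a_C|z|^p\qquad\text{for }|z|\ge|t_j|^{5/6}.
\]
Here $p=2$ if the branch is a tail, and $p=1$ otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (2), write $f_l=\delta_{jl}+z\alpha_l+w\beta_l$. In the stated region $|w|\le|t_j|^{1/6}\lesssim\eps_j$. Also $\eps_j|f_j|\asymp\eps_j$ near the node.

\emph{Upper bounds.} We claim that, for all $l$,
\begin{equation}\label{eq:upper}
\eps_l|f_l|\lesssim a_C\ \text{ in case (1)},\qquad\eps_l|\alpha_l|\lesssim a_C\ \text{ in case (2)}.
\end{equation}
This is clear if $a_C=1$ or $l\in I_C$. Otherwise $C$ is a pair of pants and $l\notin I_C$. Over the subspace $\{t_i=0:i\in I_C\}$ the component $C$ persists. There $\phi_l$ has at most simple poles on $C$, so it vanishes on $C$. Thus $f_l$, respectively $\alpha_l$, is $O(\sum_{i\in I_C}|t_i|)=O(a_C)$. This proves the claim, and with it the upper bounds in (1) and in (2) for $p=1$.

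Suppose the branch is a tail and $l\ne j$. Over $\{t_j=0\}$ the node cuts off an irreducible curve of arithmetic genus one, on which $\cL\cong\mathcal O(2x)$. A section of this bundle that vanishes at $x$ does so to order two. Hence
\begin{equation}\label{eq:tail}
z\alpha_l(z,t)=z^2\tilde\alpha_l(z,t)+O(|t_j|)
\end{equation}
with $\tilde\alpha_l=(\alpha_l(z,t)-\alpha_l(0,t))/z$. By \eqref{eq:upper} and Cauchy's estimate, $\eps_l|\tilde\alpha_l|\lesssim a_C$. This gives the upper bound for $p=2$.

\emph{Lower bounds.} In case (2) there is nothing to prove when $a_C=\eps_j$, so assume $a_C\neq\eps_j$. We look for an index $l$ with $\eps_l=a_C$ such that $f_l|C$ is nonzero at $x$ in case (1), and vanishes to order exactly $p$ at $x$ in case (2).

If $Q(C)\ne0$, Lemma \ref{lem:bpf} provides such an $l>m$, unless $C$ is a once-punctured torus. In that event the puncture is a node, since $r\ge2$, and the branch there is a tail. The flat differential on $C$ then has the required properties.

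If $C$ is a pair of pants, take $l\in I_C$ with $\eps_l=a_C$. Place the special points at $y=0,1,\infty$. If node $l$ has one branch on $C$, at $\infty$, then $\phi_l|C=dy^2/(y(y-1))$. If it has two branches, at $0$ and $\infty$, then $\phi_l|C=dy^2/y^2$, and $y=1$ is a tail. In both cases $\phi_l$ has the required properties.

Only finitely many indices occur, so one neighborhood of $x$ serves for all of them. In case (1) we get $\rho\ge\eps_l|f_l|\gtrsim a_C$. In case (2) we have $\alpha_l(0,0)\ne0$ if $p=1$, and $\tilde\alpha_l(0,0)\ne0$ in \eqref{eq:tail} if $p=2$. Thus
\[
a_C|z|^p\lesssim\eps_l|f_l|+|w|+|t_j|\lesssim\rho+\eps_j\lesssim\rho .\qedhere
\]
\end{proof}

\section{Curvature and injectivity radius}\label{sec:geometry}

The density estimate will now be used to control every derivative of the potential $u$.

Keep the notation of \S\ref{sec:stable}, and fix a small constant $0<c\le1/5$. Given $t^0\in U^*$ near the origin, write $\eps_l^0=\eps_l(t^0)$ and map the unit polydisk $\Delta^r$ into $U^*$ by
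\[
t_l=t_l^0\exp(c\zeta_l/\eps_l^0)\quad(l\le m),\qquad t_l=t_l^0+c\zeta_l\quad(l>m).
\]
For $l\le m$ we have
\begin{equation}\label{eq:logt}
\log(1/|t_l|)=(1-c\re\zeta_l)/\eps_l^0 .
\end{equation}
So each $\eps_l$ and each $a_C$ changes by only a bounded factor on $\Delta^r$. By Lemma \ref{lem:norm}, the Teichm\"uller metric on $\Delta^r$ is comparable to the Euclidean metric, uniformly in $t^0$.

\begin{theorem}[Uniform smoothness]\label{thm:smooth}
Each partial derivative of $u(\phi_1,\dots,\phi_r)$ of positive order in $\zeta,\bar\zeta$ is bounded at $\zeta=0$, independently of $t^0$.
\end{theorem}

\begin{proof}
Let $F=(\eps_1^0\phi_1,\dots,\eps_r^0\phi_r)$. This frame is holomorphic in $\zeta$, and $u(F)$ differs from $u(\phi_1,\dots,\phi_r)$ by a constant. We first show that all derivatives of
\[
A(\zeta,G)=\int_{X_{t(\zeta)}}|GF|
\]
are bounded at $\zeta=0$, for $G$ in a compact subset of $\mathrm{GL}_r(\C)$.

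Cover $Z$ by finitely many coordinate polydisks in $\cX$ on which Theorem \ref{thm:density} holds, and take a smooth partition of unity subordinate to them. Choose a smooth function $\chi$ with $\chi(y)+\chi(1-y)=1$ and $\chi(y)=0$ for $y\ge2/3$. In the chart at the $j$th node, split the cutoff function in two by means of the identity
\[
\chi\Big(\frac{\log|z|}{\log|t_j|}\Big)+\chi\Big(\frac{\log|w|}{\log|t_j|}\Big)=1 .
\]
Use $z$ as the fiber coordinate for the first piece and $w$ for the second. The two pieces are symmetric, so we discuss only the first. Now $A$ is a finite sum of integrals
\begin{equation}\label{eq:piece}
\int\vartheta(z,\zeta)\,|Gf(z,\zeta)|\,\frac{|dz|^2}{|z|^{e}},\qquad e\in\{0,1,2\},
\end{equation}
where $f=(\eps^0_lf_l)$ is holomorphic in $\zeta$ and $|f|\asymp\rho$.

At fixed $z$, the $\zeta$-derivatives of $\vartheta$ are bounded. Indeed, for $l\le m$ the derivatives of $t_l$ of order $N$ are $O(|t_l|\eps_l^{-N})=O(1)$. The same goes for $w=t_j/z$, because $|w|\le|t_j|^{1/3}$ on the support of $\vartheta$. The argument of $\chi$ has bounded derivatives by \eqref{eq:logt}.

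Suppose $(z,0)$ lies in the support of $\vartheta$. In a nodal chart, $|z|\ge|t_j^0|^{2/3}\ge|t_j(\zeta)|^{5/6}$ for all $\zeta\in\Delta^r$, since $c\le1/5$. So in every chart Theorem \ref{thm:density} gives
\[
|f(z,\zeta)|\asymp|f(z,0)|\qquad\text{for all }\zeta\in\Delta^r .
\]
By Cauchy's estimate, each $\zeta$-derivative of $f$ at $(z,0)$ is $O(|f(z,0)|)$. The Euclidean norm is smooth and homogeneous of degree one on $\C^r-\{0\}$, so the same bound holds for each derivative of $|Gf|$ in $(\zeta,G)$. Differentiating \eqref{eq:piece} under the integral sign, we find that each derivative of $A$ is $O(\int|F|)=O(1)$.

Next choose $G_0$ so that $G_0F$ is balanced at $\zeta=0$. Comparing \eqref{eq:lewis} with Lemma \ref{lem:norm}, we see that $G_0$ and $G_0^{-1}$ are bounded. Up to a constant, $u(F)$ is the maximum over Hermitian $B$ of
\[
H(\zeta,B)=\tr B-A(\zeta,e^BG_0).
\]
The derivatives of $H$ at $(0,0)$ are bounded. Its Hessian in $B$ has bounded inverse, by Proposition \ref{prop:balanced}. Repeated differentiation of the equation $\partial_BH(\zeta,B(\zeta))=0$ therefore bounds the derivatives of the maximizer $B(\zeta)$ at $0$, and hence those of $H(\zeta,B(\zeta))$.
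\end{proof}

\begin{corollary}[Bounded geometry]\label{cor:geometry}
The metric $h$ on $\T_{g,n}$ has bounded sectional curvature, and its injectivity radius is bounded below.
\end{corollary}

\begin{proof}
In the coordinates $\zeta$, the metric $h$ is comparable to the Euclidean metric and has bounded derivatives at $0$. So its curvature at $t^0$ is bounded. Since $\Mbar_{g,n}$ is compact, the bound is global.

By the Bers embedding, each point of $\T_{g,n}$ is the center of an \emph{embedded} polydisk on which the Teichm\"uller and Euclidean metrics are uniformly comparable \cite[\S8]{Mc}. Thus the volume of unit balls for $h$ is bounded below. On a complete manifold of bounded curvature, this implies a lower bound for the injectivity radius \cite[\S4]{CGT}.
\end{proof}

\section{The K\"ahler form is $d$(bounded)}\label{sec:dbounded}

To find a bounded primitive for $\omega$, we compare $\lambda_2=\det\pi_*\cL$ with two other line bundles on $\Mbar_{g,n}$.

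\begin{theorem}[Bounded primitive]\label{thm:dbounded}
The form $\omega$ is $d$(bounded) on $\T_{g,n}$.
\end{theorem}

The \emph{weight} of a Hermitian line bundle in a local holomorphic frame $\Lambda$ is $-\log\|\Lambda\|^2$. Call a smooth metric over $\M_{g,n}$ \emph{tame} if, in local frames on $\Mbar_{g,n}$, the differential of the weight is bounded in the Teichm\"uller norm. The choice of frame does not matter, since the forms $dt_l$ are bounded by Lemma \ref{lem:norm}. Tensor products and duals of tame metrics are tame.

Our metric on $\lambda_2$ has weight $2u$, so it is tame by Theorem \ref{thm:smooth}.

\head{The Hodge bundle}
Let $\lambda_1=\det\pi_*\omega_{\cX/U}$, with its $L^2$ metric; it is trivial if $g=0$. A symplectic basis of homology gives a period matrix $\tau$ and a frame for $\lambda_1$ over $\T_{g,n}$, with weight
\[
u_1=-\log\det\im\tau
\]
up to a constant. The transitive group of maps $\tau\mapsto M\tau M^{t}+S$, with $M$ and $S$ real, changes this function on Siegel space only by constants. So its gradient has constant length in the invariant metric. By the Schwarz lemma,
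\begin{equation}\label{eq:hodge}
\|du_1\|_T=O(1)\quad\text{on }\T_{g,n},
\end{equation}
uniformly in the choice of basis.

Near a stable curve, choose the basis so that the span of the $a$-cycles contains the vanishing cycles. The normalized abelian differentials then extend to a frame of $\pi_*\omega_{\cX/U}$ \cite[Ch.~III]{Fay}. Hence $\lambda_1$ is tame.

\head{The bundle $\kappa$}
Let $\kappa$ be the Deligne pairing of $\omega_{\cX/U}(D)$ with itself. The hyperbolic metrics on the fibers induce a metric on $\kappa$. This metric is continuous on $\Mbar_{g,n}$ \cite{Wol2}, \cite[\S4]{Fr}. Over $\M_{g,n}$ its curvature is a constant multiple of the Weil--Petersson form $\omega_\WP$ \cite{Wol2}, \cite{Wol3}.

Its weight is therefore bounded on the polydisks of \S\ref{sec:geometry}. So is the Euclidean Laplacian of the weight, since $\|v\|_\WP\lesssim\|v\|_T$ \cite[Prop.~2.4]{Mc}. The interior gradient estimate for Poisson's equation shows that $\kappa$ is tame.

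\begin{proof}[Proof of Theorem \ref{thm:dbounded}]
In the rational Picard group of the stack $\Mbar_{g,n}$ we have Mumford's relations
\[
\lambda_2=13\lambda_1+\psi-\delta,\qquad\kappa=12\lambda_1+\psi-\delta,
\]
where $\psi$ is the sum of the cotangent classes at the marked points and $\delta$ is the boundary class \cite[Ch.~XIII, \S7]{ACG}. Hence a positive power of $\lambda_2\otimes\lambda_1^{-1}\otimes\kappa^{-1}$ is trivial on $\Mbar_{g,n}$.

Let $f$ be the weight of a trivializing section, divided by that power. It is a smooth function on $\M_{g,n}$. By tameness and the compactness of $\Mbar_{g,n}$, we have $\|df\|_T=O(1)$. Comparing curvatures on $\T_{g,n}$ gives
\[
4\omega=i\ddb(f+u_1)+c_0\,\omega_\WP
\]
for a constant $c_0$. The first term has the primitive $-i\partial(f+u_1)$, which is bounded by \eqref{eq:hodge}. The form $\omega_\WP$ has a primitive bounded in the Teichm\"uller norm, by McMullen's theorem \cite[Thm.~1.5]{Mc}. By Theorem \ref{thm:compare}, both primitives are bounded for $h$.
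\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (Optimal distortion)]
The form $\omega$ is closed, invariant and real-analytic by \S\ref{sec:frames}, and Theorem \ref{thm:compare} gives \eqref{eq:main}. Condition (1) in the definition of K\"ahler hyperbolicity is Theorem \ref{thm:dbounded}. Condition (2) is Corollary \ref{cor:complete}, and conditions (3) and (4) are Corollary \ref{cor:geometry}.
\end{proof}

\section{Appendix. Negative bisectional curvature}

We prove Theorem \ref{thm:bisec} by adding to the Weil--Petersson metric the Siegel metric of a finite cover.

\head{The cover}
Let $S$ be the base surface. Up to homeomorphisms of $S$, only finitely many pairs of pants $P$ occur in pants decompositions of $S$. Since $\pi_1(S)$ is residually finite, there is a finite characteristic cover of $S$ in whose deck group every $\pi_1(P)$ has nonabelian image. A boundary curve generates a proper subgroup of this image. So each component of the preimage of $P$ has at least two boundary curves over each boundary curve of $P$.

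For $X\in\T_{g,n}$, let $\widetilde X$ be the corresponding cover with its punctures filled in. The periods of $\widetilde X$ give a holomorphic map $\tau$ from $\T_{g,n}$ to a Siegel space. Let $\|v\|_S$ be the pullback of the Siegel metric. It is invariant under the mapping class group, because the cover is characteristic. We will show that
\[
h''(v,v)=\|v\|_\WP^2+\|v\|_S^2
\]
has the required properties.

By Rauch's variational formula, $\|v\|_S$ is a constant multiple of the Hilbert--Schmidt norm of the form $\int_{\widetilde X}\mu\,\alpha\alpha'$ on abelian differentials. In particular,
\begin{equation}\label{eq:rauch}
\Big|\int_{\widetilde X}\mu\,\alpha^2\Big|\lesssim\|\alpha\|_{L^2}^2\,\|v\|_S .
\end{equation}

\begin{lemma}\label{lem:short}
If $\gamma$ is a simple closed geodesic on $X$ of sufficiently small length $\ell=\ell_\gamma(X)$, then
\[
|(\partial\log\ell_\gamma)(v)|\lesssim\|v\|_S+\ell^{1/2}\|v\|_T .
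\]
\end{lemma}

\begin{proof}
Take a pants decomposition of $X$ by geodesics of bounded length \cite[Ch.~5]{Bus}. It contains $\gamma$, by the collar lemma. Form the graph whose edges are the lifts of $\gamma$ and whose vertices are the adjacent lifted pants. Every vertex has valence at least two, so the graph contains an embedded cycle.

Let $A_1,\dots,A_N$ be the lifts of a slightly shrunken standard collar about $\gamma$ that correspond to the edges of this cycle. They are flat cylinders of circumference $1$ and common height $L\asymp1/\ell$. Give each a coordinate $\xi=x+iy$, with $x\in\mathbb R/\mathbb Z$ and $y$ increasing along the cycle.

There is a closed real $1$-form $\beta$ on $\widetilde X$ that equals $dx$ on each $A_i$ and has $L^2$ norm $O(1)$ elsewhere. To construct it, remove the shrunken collars and cusp neighborhoods from each lifted pair of pants on the cycle. Prescribe $dx$ near the two boundary curves used by the cycle, and $0$ near the others. The total boundary period is zero, so these data extend to a closed form. Its norm can be taken bounded, since the truncated pants and their covers range in a compact family. Set $\beta=0$ on the rest of $\widetilde X$.

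The harmonic form $\beta_0$ cohomologous to $\beta$ satisfies $\|\beta_0\|^2\le\|\beta\|^2=NL+O(1)$. On $A_i$ the form $\beta_0-dx$ is exact, hence orthogonal to $dx$. It follows that
\[
\sum_i\|\beta_0-dx\|^2_{A_i}+\|\beta_0\|^2_{\widetilde X-\bigcup A_i}=O(1).
\]
So the abelian differential $\alpha=\beta_0+i{*}\beta_0$ is within $O(1)$ in $L^2$ of the form $\alpha_0$ equal to $d\xi$ on $\bigcup A_i$ and $0$ elsewhere. Therefore $\|\alpha\|^2\asymp1/\ell$ and $\|\alpha^2-\alpha_0^2\|_{L^1}=O(\ell^{-1/2})$.

By \cite[Thm.~4.2 and its proof]{Mc}, $\partial\log\ell_\gamma$ is within $O(\ell)$ in $L^1$ of a multiple of the pushforward of $\alpha_0^2$, and the multiplier has size $\asymp\ell$. Apply \eqref{eq:rauch} with $\|\mu\|_\infty=\|v\|_T$ to obtain the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bisec}]
We have $\|v\|_\WP\lesssim\|v\|_T$, and $\|v\|_S\lesssim\|v\|_T$ by the Schwarz lemma. In the other direction, \cite[Lemma 5.3]{Mc} states that for small $\eps$,
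\[
\|v\|_T^2\le A(\eps)\|v\|_\WP^2+B\sum_{\ell_\gamma(X)<\eps}|(\partial\log\ell_\gamma)(v)|^2 ,
\]
with $B$ independent of $\eps$. By Lemma \ref{lem:short}, the sum is $O(\|v\|_S^2+\eps\|v\|_T^2)$. Fixing $\eps$ small enough, we get $h''(v,v)\asymp\|v\|_T^2$. In particular $h''$ is complete and of finite volume.

The K\"ahler form of $h''$ is a linear combination of $\omega_\WP$ and $i\ddb\log\det\im\tau$. Both are $d$(bounded), as in \S\ref{sec:dbounded}. On the embedded Bers polydisks, the derivatives of $\omega_\WP$ at the center are bounded \cite[\S8]{Mc}. The same holds for the Siegel form: send the image of the center to the origin of the bounded model of Siegel space, and apply Cauchy's estimate to $\tau$. Bounded geometry follows as in Corollary \ref{cor:geometry}, so $h''$ is K\"ahler hyperbolic.

Finally, the graph of $\tau$ realizes $(\T_{g,n},h'')$ as a complex submanifold of the product of the Weil--Petersson and Siegel spaces. The first factor has negative bisectional curvature \cite{Tr}, \cite{Wol1}, and the second has nonpositive bisectional curvature. In both, the holomorphic sectional curvature is at most some $-c<0$. Bisectional curvature does not increase on passing to a complex submanifold. So for $v,w\ne0$ the curvature tensor of $h''$ satisfies
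\[
R(v,\bar v,w,\bar w)<0,\qquad R(v,\bar v,v,\bar v)\le-c\,(\|v\|_\WP^4+\|v\|_S^4)\le-\tfrac c2\,h''(v,v)^2 .
\]
Summing over an orthonormal basis that contains $v$ gives the bound on the Ricci curvature.
\end{proof}

\begin{thebibliography}{Wol3}

\bibitem[AB]{AB} L. Ahlfors and L. Bers, Riemann's mapping theorem for variable metrics, \emph{Ann. of Math.} 72 (1960).

\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of Algebraic Curves, Vol. II}, Springer, 2011.

\bibitem[Bm]{Bm} R. Berman, Relative K\"ahler--Ricci flows and their quantization, \emph{Anal. PDE} 6 (2013).

\bibitem[Bn]{Bn} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, \emph{Ann. of Math.} 169 (2009).

\bibitem[BG]{BG} L. Bers and L. Greenberg, Isomorphisms between Teichm\"uller spaces, in \emph{Advances in the Theory of Riemann Surfaces}, Ann. of Math. Studies 66, 1971.

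\bibitem[Bus]{Bus} P. Buser, \emph{Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, \emph{J. Differential Geom.} 17 (1982).

\bibitem[Ch]{Ch} B.-Y. Chen, Equivalence of the Bergman and Teichm\"uller metrics on Teichm\"uller spaces, arXiv:math/0403130.

\bibitem[Do]{Do} S. Donaldson, Some numerical results in complex differential geometry, \emph{Pure Appl. Math. Q.} 5 (2009).

\bibitem[Fay]{Fay} J. Fay, \emph{Theta Functions on Riemann Surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[Fr]{Fr} G. Freixas i Montplet, An arithmetic Riemann--Roch theorem for pointed stable curves, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009); arXiv:0710.3374.

\bibitem[Gr]{Gr} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory, \emph{J. Differential Geom.} 33 (1991).

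\bibitem[Jo]{Jo} F. John, Extremum problems with inequalities as subsidiary conditions, in \emph{Studies and Essays Presented to R. Courant}, Interscience, 1948.

\bibitem[Le]{Le} D. R. Lewis, Finite dimensional subspaces of $L_p$, \emph{Studia Math.} 63 (1978).

\bibitem[LSY]{LSY} K. Liu, X. Sun and S.-T. Yau, Canonical metrics on the moduli space of Riemann surfaces I, II, \emph{J. Differential Geom.} 68 (2004) and 69 (2005).

\bibitem[Lo]{Lo} E. Looijenga, Smooth Deligne--Mumford compactifications by means of Prym level structures, \emph{J. Algebraic Geom.} 3 (1994).

\bibitem[Mas]{Mas} H. Masur, The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space, \emph{Duke Math. J.} 43 (1976).

\bibitem[Mc]{Mc} C. McMullen, The moduli space of Riemann surfaces is K\"ahler hyperbolic, \emph{Ann. of Math.} 151 (2000).

\bibitem[Tr]{Tr} A. Tromba, On a natural algebraic affine connection on the space of almost complex structures and the curvature of Teichm\"uller space with respect to its Weil--Petersson metric, \emph{Manuscripta Math.} 56 (1986).

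\bibitem[Wol1]{Wol1} S. Wolpert, Chern forms and the Riemann tensor for the moduli space of curves, \emph{Invent. Math.} 85 (1986).

\bibitem[Wol2]{Wol2} S. Wolpert, The hyperbolic metric and the geometry of the universal curve, \emph{J. Differential Geom.} 31 (1990).

\bibitem[Wol3]{Wol3} S. Wolpert, Cusps and the family hyperbolic metric, \emph{Duke Math. J.} 138 (2007).

\bibitem[Ye]{Ye} S.-K. Yeung, Quasi-isometry of metrics on Teichm\"uller spaces, \emph{Int. Math. Res. Not.} (2005).

\end{thebibliography}
\end{document}
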